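\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, mathrsfs, bbm, a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\op}{\operatorname}
\newcommand{\Tr}{\op{Tr}}
\newcommand{\bO}{\op{O}}
\newcommand{\car}{\mathbbm{1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

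\title[Sharp Weyl Laws on Noncommutative Manifolds]{Sharp Weyl Laws on Noncommutative Manifolds\\ and Connes' Reconstruction Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Connes' orientability axiom forces Weyl's law with H\"ormander's remainder. If a regular spectral triple is orientable in degree $p\geq 2$, then its counting function either grows exponentially or equals $c\lambda^p+\bO(\lambda^{p-1})$ with $c>0$. No summability is assumed. Conversely, every spectrum whose positive and negative parts obey the same law of this form comes from such a triple. Hence nonclassical Weyl laws never occur on noncommutative manifolds, and Connes' integrands there are both hypermeasurable and spectrally measurable. We then prove Connes' reconstruction conjecture for commutative spectral triples under its original five conditions. The strong regularity and antisymmetry assumptions of Connes' theorem can be removed, and so can the dimension axiom.
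\end{abstract}
\maketitle

\section{Introduction}

The work of Ponge--Tian~\cite{PT1, PT2} shows that the finer properties of Connes' integral are governed by Weyl laws. Spectral measurability concerns the leading term, and hypermeasurability concerns the remainder. In their examples the Weyl law is supplied by microlocal analysis or by number theory. In the semiclassical theory of spectral triples~\cite{MSZ, Po} it is a hypothesis, or it is deduced from a Tauberian hypothesis.

Our first goal is to determine which Weyl laws noncommutative manifolds actually obey. We show that two of Connes' axioms, regularity and orientability, already imply the sharp law of Avakumovi\'c and H\"ormander~\cite{Av, Ho}, unless the growth is exponential. They put no other constraint on the spectrum.

Our second goal is to apply this to commutative geometry. We prove that Connes' axioms~\cite{Co96} characterize smooth manifolds in the form in which he first stated them, and that the dimension axiom is redundant.

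\subsection{Orientable spectral triples}
Fix an integer $p\geq 1$. A \emph{spectral triple} $(\sA,\sH,D)$ consists of an infinite-dimensional Hilbert space $\sH$, a unital $*$-algebra $\sA$ of bounded operators on $\sH$, and a selfadjoint operator $D$ with compact resolvent, such that $da:=[D,a]$ is bounded for all $a\in \sA$. If $p$ is even, we are also given a selfadjoint involution $\gamma$ that commutes with $\sA$ and anticommutes with $D$. If $p$ is odd, we put $\gamma=1$.

Let $\sR$ be the algebra of operators in the domain of all powers of $[|D|,\cdot\,]$, and set
\[
 \sA_D:=\{a\in \sR;\ \gamma a=a\gamma,\ da\in \sR\}.
\]
The triple is \emph{regular} if $\sA\subseteq \sA_D$. For a Hochschild chain $c=\sum a_0\otimes \cdots \otimes a_p$ we write
\[
 \pi(c)=\sum a_0\,da_1\cdots da_p .
\]
A regular triple is \emph{$p$-orientable} if $\pi(c)=\gamma$ for some Hochschild cycle $c\in Z_p(\sA,\sA_D)$. Connes~\cite{Co96} takes the coefficients $a_0$ in $\sA$ in the commutative case, and in $\sA\otimes\sA^{\op{op}}$ for real spectral triples. Our definition covers both.

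\subsection{Sharp Weyl laws}
Set $N(\lambda)=\Tr \car_{[0,\lambda]}(|D|)$ and $N^\pm(\lambda)=\Tr\car_{(0,\lambda]}(\pm D)$. We say that $D$ has \emph{exponential growth} if there is $\varepsilon>0$ such that $N(\lambda)\geq e^{\varepsilon\lambda}$ for all large $\lambda$. We denote by $\sA^c$ the algebra of operators in $\sR$ that commute with $\sA$.

\begin{theoremalph}[see Theorem~\ref{thm:Weyl}]\label{thm:A}
Let $(\sA,\sH,D)$ be regular and $p$-orientable, with $p\geq 2$. If $D$ does not have exponential growth, then there is a positive linear functional $\tau$ on $\sA^c$, with $\tau(1)>0$, such that
\[
 \Tr\big(T\,\car_{(0,\lambda]}(\pm D)\big)=\tfrac12\tau(T)\lambda^p+\bO(\lambda^{p-1})\qquad \forall T\in \sA^c .
\]
In particular, $N(\lambda)=\tau(1)\lambda^p+\bO(\lambda^{p-1})$.
\end{theoremalph}

For $p=1$ we obtain the same statement with remainder $\bO(\log\lambda)$. The exponential case does occur (Example~\ref{ex:exp}).

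The closest earlier results are Connes' character formula~\cite[IV.2.$\gamma$]{Co94} and its refinements~\cite{CPRS, CRSZ, SZ}. They all take summability of order $p$ as a hypothesis. Under that hypothesis Sukochev--Zanin~\cite{SZ} continue $\Tr(\gamma\pi(c)(1+D^2)^{-s/2})$ meromorphically to $\Re s>p-1$, and Ikehara's theorem then gives the leading term of $N(\lambda)$. Theorem~\ref{thm:A} proves the summability and gives the optimal remainder.

The proof uses no wave parametrix and no Tauberian theorem. From the cycle $c$ we extract a sum of commutators that plays the role of Euler's identity. Its trace vanishes, and this says that the density of eigenvalues divided by $\lambda^{p-1}$ is nearly constant. The splitting of $da$ and the coboundary computations that we use come from the proofs of the character formula. Commutator identities have been used in a related way by Harrell--Stubbe~\cite{HS} and Higson~\cite{Hi}.

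\subsection{Spectral characterization of orientability}
Theorem~\ref{thm:A} has a converse.

\begin{theoremalph}[see Theorem~\ref{thm:converse}]\label{thm:B}
Let $p\geq 2$. Let $D$ be a selfadjoint operator with compact resolvent, graded if $p$ is even, which does not have exponential growth. Then $D$ is the Dirac operator of a regular $p$-orientable spectral triple if and only if there is $\kappa>0$ such that
\[
 N^\pm(\lambda)=\kappa\lambda^p+\bO(\lambda^{p-1}).
\]
\end{theoremalph}

Theorem~\ref{thm:A} and its version for $p=1$ rule out every nonclassical law $N(\lambda)\sim c\lambda^r(\log\lambda)^q$ with $q\neq 0$. For instance, consider the operator whose eigenvalues are the imaginary parts of the non-trivial zeros of Riemann's zeta function (see~\cite{Co24, PT2}). It is not the Dirac operator of a regular orientable spectral triple, whatever the algebra and the degree.

\subsection{Connes' integration}
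Hypermeasurability and spectral measurability are incomparable in general~\cite{PT2}. On noncommutative manifolds both hold. By a \emph{real structure} we mean an antiunitary operator $J$ such that $JD=\pm DJ$, $J\gamma=\pm\gamma J$, and $J\sA J^{-1}$ commutes with $\sA$.

\begin{theoremalph}[see Corollary~\ref{cor:real}]\label{thm:C}
Let $(\sA,\sH,D)$ be regular and $p$-orientable, with a real structure and without exponential growth. For every $a\in \sA$, the operator $|D|^{-p/2}a|D|^{-p/2}$ is hypermeasurable and spectrally measurable in $\sL_{1,\infty}$.
\end{theoremalph}

Thus, eigenvalue asymptotics of the kind on which the semiclassical Weyl laws of~\cite{MSZ, Po} rest follow from the axioms. If summability is assumed, the hypermeasurability part can also be read off from~\cite{CRSZ}.

\subsection{Connes' reconstruction conjecture}
For commutative $\sA$, Connes~\cite{Co96, Co13} proposed the following five conditions as a characterization of closed oriented manifolds.
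\begin{enumerate}
 \item \emph{Dimension}: $N(\lambda)=\bO(\lambda^p)$.
 \item \emph{Order one}: $[da,a']=0$ for all $a,a'\in \sA$.
 \item \emph{Regularity}.
 \item \emph{Orientability}, with a cycle $c\in Z_p(\sA,\sA)$.
 \item \emph{Finiteness and absolute continuity}: $\sH^\infty:=\bigcap_k\op{dom}D^k$ is a finitely generated projective $\sA$-module, with a Hermitian structure\footnote{That is, a positive $\sA$-valued Hermitian form such that every $\sA$-linear map $\sH^\infty\rightarrow\sA$ is of the form $(\xi|\cdot)$. Inner products are linear in the second variable.} $(\cdot|\cdot)$ such that $\langle \xi,\eta\rangle=\mu((\xi|\eta))$. Here $\mu(a)$ is the noncommutative integral of $a|D|^{-p}$.
\end{enumerate}
In~\cite{Co13} he proved that $\sA$ is the algebra of smooth functions on a manifold under two further assumptions. The first is that $c$ is antisymmetric. The second is \emph{strong regularity}, which asks every endomorphism of $\sH^\infty$ to lie in $\sR$. It can be traded for the assumption that $\sA''$ acts with the multiplicity of a spinor bundle. Strong regularity does not follow from (1)--(5), as one sees from the direct sum of the Dirac operators of two metrics with the same volume form.

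\begin{theoremalph}[see Theorem~\ref{thm:rec}]\label{thm:D}
Let $(\sA,\sH,D)$ be a commutative spectral triple satisfying (2)--(5), where $\mu$ may be any positive linear functional on $\sA$. Then $\sA=C^\infty(X)$ for a closed orientable smooth manifold $X$ of dimension $p$.
\end{theoremalph}

We keep Connes' strategy of exponentiating the derivations $a\mapsto(\xi|da\,\eta)$; see also the earlier work of Rennie--V\'arilly~\cite{RV}. The new step is to use the Weyl law first, to show that these derivations have rank exactly $p$. This makes $D$ elliptic before any chart is known to exist. Elliptic estimates then replace strong regularity, and a compactness argument replaces Voiculescu's obstruction.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:Weyl} proves the Weyl law, and Section~\ref{sec:converse} proves its converse. Section~\ref{sec:int} treats measurability. Section~\ref{sec:rec} proves the reconstruction theorem.

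\section{Preliminaries}\label{sec:prelim}
This section gathers the facts we need about regular operators, Hochschild cycles and singular traces. The letter $C$ denotes constants that may change from line to line.

\subsection{Regular operators}
Set
\[
 L=\max(|D|,1),\qquad F=DL^{-1},\qquad \delta=[L,\cdot\,].
\]
The operators $L-|D|$ and $F^2-1$ are finite-rank functions of $D$. Thus $\sR$ is also the domain of all powers of $\delta$. It is a $*$-algebra whose elements preserve $\sH^\infty$. By Fourier inversion it contains all smooth functions of commuting selfadjoint elements of $\sR$. Note that $\delta(\sA_D)\subseteq\sA_D$.

Since $L^{-1}X=(X-L^{-1}\delta(X))L^{-1}$, the space $\sI:=\sR L^{-1}$ is a two-sided ideal of $\sR$. It is stable under $\delta$, and so $\delta$ acts on the algebra $\sQ:=\sR/\sI$. For $a\in\sA_D$ we write
\[
 da=\alpha(a)+\beta(a),\qquad \alpha(a):=F\delta(a),\qquad \beta(a):=[F,a]L .
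\]

\begin{lemma}\label{lem:F}
In $\sQ$ we have $F^2=1$ and $F\gamma F=(-1)^{p+1}\gamma$. For $a\in\sA_D$, the class of $F$ commutes with $a$, $\delta(a)$ and $\alpha(a)$, and anticommutes with $\beta(a)$. The maps $\alpha,\beta:\sA_D\rightarrow\sQ$ are derivations.
\end{lemma}
\begin{proof}
The first sentence is clear. We have $\beta(a)=da-\alpha(a)\in\sR$, and so $[F,a]\in\sI$. The same applies to $\delta(a)\in\sA_D$. Next, $F\beta(a)+\beta(a)F=[F^2-1,a]L\in\sI$. Finally, $\alpha$ is a derivation because $F$ commutes with $\sA_D$ in $\sQ$, and hence so is $\beta=d-\alpha$.
\end{proof}

\subsection{Hochschild cycles}
Let $\sM$ be an algebra with a homomorphism $\sA\rightarrow\sM$. For a cochain $\psi\in C^k(\sA,\sM)$ and a chain $c=\sum a_0\otimes\cdots\otimes a_k\in C_k(\sA,\sM)$, set $\iota_\psi(c)=\sum a_0\psi(a_1,\ldots,a_k)$. If $\psi$ has degree $k-1$, then the formulas for the Hochschild boundary and coboundary $b$ differ only in their last terms, and we get
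\begin{equation}\label{eq:hoch}
 \iota_{b\psi}(c)-\iota_\psi(bc)=(-1)^k\sum\big[a_0\psi(a_1,\ldots,a_{k-1}),a_k\big].
\end{equation}
Given a $p$-cycle $c$ and derivations $\partial_1,\ldots,\partial_p:\sA\rightarrow\sM$, we set
\[
 \langle\partial_1,\ldots,\partial_p\rangle:=\sum a_0\,\partial_1(a_1)\cdots\partial_p(a_p)\ \in\ \sM/[\sM,\sA].
\]
Derivations are cocycles, and the cup product of a cocycle and a coboundary is a coboundary. Therefore~(\ref{eq:hoch}) gives two rules.
\begin{itemize}
 \item[(H1)] The bracket vanishes if one of the $\partial_i$ is inner.
 \item[(H2)] Any linear relation between cup products $\partial\cup\partial'$ that holds modulo coboundaries may be applied in two adjacent slots of the bracket.
\end{itemize}
We obtain such relations from the identity
\begin{equation}\label{eq:homotopy}
 b(\epsilon\circ\partial)=-(\partial\cup\epsilon+\epsilon\cup\partial),
\end{equation}
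which holds for any derivations $\partial:\sA\rightarrow\sM$ and $\epsilon:\sM\rightarrow\sM$.

\subsection{Measurability}
We use the terminology of~\cite{PT2}. An operator $S\in\sL_{1,\infty}$ is \emph{hypermeasurable} if all normalized traces agree on it. By~\cite[Section~3]{PT2} (see also~\cite{CRSZ}), this holds with common value $t$ if and only if its eigenvalues satisfy
\begin{equation}\label{eq:hyper}
 \sum_{j<n}\lambda_j(S)=t\log n+\bO(1).
\end{equation}
A selfadjoint $S$, with positive and negative eigenvalues $\pm\lambda_j^\pm(S)$, is \emph{spectrally measurable} if both limits $\lim j\lambda^\pm_j(S)$ exist. For general $S$ this is required of the real and imaginary parts.

We also need a result of Kalton--Lord--Potapov--Sukochev~\cite[Section~5]{KLPS}. Let $V\in\sL_{1,\infty}$ be positive and injective, with orthonormal eigenbasis $(e_j)$ ordered by non-increasing eigenvalues. Then, for every bounded operator $T$,
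\begin{equation}\label{eq:KLPS}
 \sum_{j<n}\lambda_j(TV)=\sum_{j<n}\langle e_j,TVe_j\rangle+\bO(1).
\end{equation}

\section{Sharp Weyl Laws}\label{sec:Weyl}
In this section $(\sA,\sH,D)$ is a regular $p$-orientable spectral triple with cycle $c$. We fix an orthonormal basis $(e_j)$ such that $Le_j=\ell_je_j$, with $\ell_j$ non-decreasing. The letter $r$ denotes the variable on $[1,\infty)$. Functions in $C_c^\infty([1,\infty))$ need not vanish at $r=1$.

\subsection{Commutator identities}
Orientability enters only through the next lemma. On $\R^p$ the $y_i$ would be the coordinates and the $\omega_i$ would be multiples of the Dirac matrices.

\begin{lemma}\label{lem:frame}
The following hold.
\begin{enumerate}
\item There are finitely many $\omega_i\in\sR$ and $y_i\in\sA$ such that
\begin{gather}
 \sum[\omega_i,y_i]=0,\qquad \sum\omega_i\,dy_i=1,\label{eq:frame1}\\
 \sum\omega_iF\delta(y_i)\equiv\frac1p,\qquad \sum\omega_i\delta(y_i)\equiv\frac1pF\qquad \bmod\ \sI+[\sR,\sA].\label{eq:frame2}
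\end{gather}
\item The two-sided ideal of $\sR$ generated by $\sI$ and $\delta(\sA)$ contains $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each term of $c$ take $\omega_i=\gamma a_0\,da_1\cdots da_{p-1}$ and $y_i=a_p$. The first identity in~(\ref{eq:frame1}) is~(\ref{eq:hoch}) for the cocycle $d\cup\cdots\cup d$ of degree $p-1$. The second is $\gamma\pi(c)=1$.

We now work in $\sM=\sQ$. By~(\ref{eq:homotopy}) and Lemma~\ref{lem:F},
\[
 b\big(F\,\delta\circ\beta\big)=\beta\cup\alpha-\alpha\cup\beta,\qquad b\big(F\,\delta\circ\alpha\big)=-2\,\alpha\cup\alpha .
\]
By (H2), inside a bracket we may move $\alpha$ past $\beta$, and a bracket with two entries $\alpha$ vanishes. Expanding $d=\alpha+\beta$ we get
\[
 1=\gamma\langle\beta,\ldots,\beta\rangle+p\,\gamma\langle\beta,\ldots,\beta,\alpha\rangle,\qquad \langle d,\ldots,d,\alpha\rangle=\langle\beta,\ldots,\beta,\alpha\rangle .
\]
Multiplication by $F$ or $\gamma$, on either side, preserves $[\sQ,\sA]$. By Lemma~\ref{lem:F}, conjugation by $F$ changes the sign of $\gamma\langle\beta,\ldots,\beta\rangle$, and fixes $1$ and $\gamma\langle\beta,\ldots,\beta,\alpha\rangle$. Hence $\gamma\langle\beta,\ldots,\beta\rangle=0$ and $\gamma\langle d,\ldots,d,\alpha\rangle=1/p$. This is the first congruence in~(\ref{eq:frame2}). Multiplying it by $F$ on the right gives the second.

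For (2), set $z=\gamma\sum a_0\beta(a_1)\cdots\beta(a_p)\in\sQ$. Then $1-z$ lies in the ideal generated by $\delta(\sA)$. As $FzF=-z$, so does $(1-z)+F(1-z)F=2$.
\end{proof}

\subsection{Trace estimates}
For a function $u\geq0$ on $[1,\infty)$ we define the one-sided maximal function
\[
 u^\sharp(x):=\sup_{y\geq x}\,(1+y-x)^{-2}u(y).
\]
If $m\geq0$ is non-increasing, then $m^\sharp=m$ and $(mu)^\sharp\leq mu^\sharp$. If $u$ has compact support, then so does $u^\sharp$. This is why no a priori bound on $N(\lambda)$ is needed below.

\begin{lemma}\label{lem:kernel}
Let $X,Y\in\sR$ have matrices $(X_{jl})$ and $(Y_{jl})$ in the basis $(e_j)$. Let $K(x,y)$ be a function whose modulus is at most $(1+|x-y|)^2$ times the supremum of $u$ between $x$ and $y$. Then
\[
 \sum_{j,l}\big|K(\ell_j,\ell_l)X_{lj}Y_{jl}\big|\leq C\Tr u^\sharp(L),
\]
where $C$ depends only on $X$ and $Y$.
\end{lemma}
\begin{proof}
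We have $|K(x,y)|\leq(1+|x-y|)^4u^\sharp(\min(x,y))$. The operator $\delta^4(Y)$ is bounded and has matrix $(\ell_j-\ell_l)^4Y_{jl}$. By the Cauchy--Schwarz inequality, the sum of $(1+|\ell_j-\ell_l|)^4|X_{lj}Y_{jl}|$ over either index is therefore bounded uniformly in the other index. Summing first over the index of the larger eigenvalue gives the estimate.
\end{proof}

For $g\in C_c^\infty([1,\infty))$ we have $\Tr([X,Y]g(L))=\sum(g(\ell_l)-g(\ell_j))X_{lj}Y_{jl}$. It follows that, for each $Z\in\sI+[\sR,\sR]$,
\begin{equation}\label{eq:negligible}
 \big|\Tr\big(Zg(L)\big)\big|\leq C_Z\Tr\big(|g'|+r^{-1}|g|\big)^\sharp(L).
\end{equation}
Given a function $\varphi$, we set $E_\varphi:=|\varphi''|+r^{-1}|\varphi'|+r^{-2}|\varphi|$.

\begin{proposition}\label{prop:Euler}
Let $T\in\sA^c$. There is $C>0$ such that, for all $\varphi,g\in C_c^\infty([1,\infty))$,
\begin{align}
 \Big|\Tr\Big(T\Big(\varphi'+\frac{p-1}{r}\varphi\Big)(L)\Big)\Big|&\leq C\Tr E_\varphi^\sharp(L),\label{eq:Euler}\\
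 \big|\Tr\big(TFg(L)\big)\big|&\leq C\Tr\big(|g'|+r^{-1}|g|\big)^\sharp(L).\label{eq:sign}
\end{align}
\end{proposition}
\begin{proof}
As $T$ commutes with the $y_i$, the first identity in~(\ref{eq:frame1}) shows that, for every finite-rank operator $S$,
\begin{equation}\label{eq:sumrule}
 \sum_i\Tr\big(T\omega_i[S,y_i]\big)=\sum_i\Tr\big(T[y_i,\omega_i]S\big)=0 .
\end{equation}
Take $S=Dk(L)$ with $k=\varphi/r$. Then $[S,y_i]=dy_i\,k(L)+FL[k(L),y_i]$, and the second identity in~(\ref{eq:frame1}) gives
\[
 \Tr\big(Tk(L)\big)+\sum_i\Tr\big(T\omega_iF\,L[k(L),y_i]\big)=0 .
\]
Set $h=rk'$. The matrix of $L[k(L),y_i]-\delta(y_i)h(L)$ is $K(\ell_j,\ell_l)(y_i)_{jl}$, where
\[
 K(x,y)=\int_y^x\big((x-t)k'(t)+h(t)-h(y)\big)\,dt .
\]
We have $|k'|+|h'|+r^{-1}|h|\leq CE_\varphi$. By Lemma~\ref{lem:kernel} we may therefore replace $L[k(L),y_i]$ by $\delta(y_i)h(L)$, with an error at most $C\Tr E_\varphi^\sharp(L)$. Multiplication by $T$ preserves $\sI+[\sR,\sA]$. By~(\ref{eq:frame2}) and~(\ref{eq:negligible}) we may then replace $\sum T\omega_iF\delta(y_i)$ by $T/p$, with an error of the same size. Since $pk+h=\varphi'+(p-1)\varphi/r$, this proves~(\ref{eq:Euler}).

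Next, take $S=G(L)$ in~(\ref{eq:sumrule}), with $G(r)=-\int_r^\infty g$. By Taylor's formula and Lemma~\ref{lem:kernel} we may replace $[G(L),y_i]$ by $\delta(y_i)g(L)$, with an error at most $C\Tr|g'|^\sharp(L)$. The second congruence in~(\ref{eq:frame2}) and~(\ref{eq:negligible}) then yield~(\ref{eq:sign}).
\end{proof}

Let $\nu_T$ be the measure on $[1,\infty)$ with a mass $\ell_j^{1-p}\langle e_j,Te_j\rangle$ at $\ell_j$ for each $j$, and set $\nu=\nu_1$. Note that $|\nu_T|\leq\|T\|\nu$. For $\varphi=r^{1-p}\psi$ we have $E_\varphi\leq Cr^{1-p}E_\psi$, and so~(\ref{eq:Euler}) gives
\begin{equation}\label{eq:flux}
 \Big|\int\psi'\,d\nu_T\Big|\leq C_T\int E_\psi^\sharp\,d\nu\qquad\forall\psi\in C_c^\infty([1,\infty)).
\end{equation}

\subsection{Eigenvalues in unit intervals}
We first bound $\nu$ locally. The idea is to choose $\psi$ so that the right-hand side of~(\ref{eq:flux}) is absorbed by the left-hand side.

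\begin{lemma}\label{lem:window}
If $D$ does not have exponential growth, then $\sup_{\lambda\geq1}\nu([\lambda,\lambda+1])<\infty$.
\end{lemma}
\begin{proof}
Let $C_1\geq1$ be a constant for~(\ref{eq:flux}) with $T=1$, and set $R=24C_1$. Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\Lambda\geq\lambda+1$ define
\[
 v(r)=\frac{1}{1+R^{-2}(r-\lambda)^2}+r^{-3/2},\qquad m(r)=\frac{\chi(r-\Lambda)}{1+e^{(r-\lambda)/R}},\qquad u=vm,\qquad\psi(r)=\int_r^\infty u .
\]
We have $|v'|\leq2(R^{-1}+r^{-1})v$, and $v^\sharp\leq2v$ by Peetre's inequality. The function $m$ is non-increasing, so $\psi\leq m\int_1^\infty v\leq6Rm\leq6Rr^{3/2}u$. Therefore,
\[
 E_\psi^\sharp\leq\big(6R^{-1}+18Rr^{-1/2}\big)u+Ce^{(\lambda-\Lambda)/R}\car_{[1,\Lambda+1]},
\]
where the last term comes from $\chi'$. We have $C_1(6R^{-1}+18Rr^{-1/2})\leq\frac12$ for $r\geq r_0$, with $r_0$ independent of $\lambda$ and $\Lambda$. On $[1,r_0]$ we use $u\leq2$. As $\psi'=-u$, the estimate~(\ref{eq:flux}) gives
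\[
 \int u\,d\nu\leq\frac12\int u\,d\nu+C+Ce^{(\lambda-\Lambda)/R}N(\Lambda+1),
\]
with $C$ independent of $\lambda$ and $\Lambda$. The integral is finite, and $u\geq\frac18$ on $[\lambda,\lambda+1]$. Since $D$ does not have exponential growth, the last term tends to $0$ along some sequence $\Lambda\rightarrow\infty$. Thus $\nu([\lambda,\lambda+1])\leq16C$.
\end{proof}

\subsection{The Weyl law}
Set $R_p(\lambda)=\lambda^{p-1}$ for $p\geq2$, and $R_1(\lambda)=\log\lambda$.

\begin{theorem}\label{thm:Weyl}
Suppose that $D$ does not have exponential growth. There is a positive linear functional $\tau$ on $\sA^c$, with $\tau(1)>0$, such that, for all $T\in\sA^c$,
\begin{gather}
 \Tr\big(T\car_{[0,\lambda]}(|D|)\big)=\tau(T)\lambda^p+\bO(R_p(\lambda)),\label{eq:Weyl}\\
 \Tr\big(T\car_{(0,\lambda]}(\pm D)\big)=\tfrac12\tau(T)\lambda^p+\bO(R_p(\lambda)).\label{eq:Weylpm}
\end{gather}
\end{theorem}
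\begin{proof}
By Lemma~\ref{lem:window} we have $\int E^\sharp\,d\nu\leq C\sum_{n\geq 1}\sup_{[n,n+1]}E$ for every function $E\geq0$. Fix a smooth $\vartheta\geq0$ supported in $[0,1]$ with integral $1$. For a bounded interval $I$ set $u_I=\car_I*\vartheta$. Then $\int u_I\,d\nu_T=\nu_T(I)+\bO(1)$, uniformly in $I$.

Set $I_k=(2^k,2^{k+1}]$ and $m_k=2^{-k}\nu_T(I_k)$. Given an interval $I\subseteq I_k$, define $\psi$ by $\psi(1)=0$ and
\[
 \psi'=u_I-2^{-k-1}|I|\,u_{I_{k+1}} .
\]
Then $\psi$ is supported in $[2^k,2^{k+2}+1]$, with $|\psi|\leq2^k$ and $|\psi'|\leq1$. Moreover, $\psi''$ is bounded and is supported in four unit intervals. Hence $\int E_\psi^\sharp\,d\nu=\bO(1)$, and~(\ref{eq:flux}) gives
\[
 \nu_T(I)=m_{k+1}|I|+\bO(1),
\]
uniformly in $k$ and $I$. Taking $I=I_k$ shows that $m_k-m_{k+1}=\bO(2^{-k})$. Thus $m_k$ has a limit, which we denote by $p\,\tau(T)$, and $m_k=p\,\tau(T)+\bO(2^{-k})$. It follows that $\nu_T(I)=p\,\tau(T)|I|+\bO(1)$. Integrating by parts we get
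\[
 \int_{(2^k,t]}r^{p-1}\,d\nu_T=\tau(T)\big(t^p-2^{kp}\big)+\bO\big(2^{k(p-1)}\big),\qquad t\in I_k .
\]
Summing over $k$ gives~(\ref{eq:Weyl}), which also shows that $\tau$ is linear and positive.

Now apply~(\ref{eq:sign}) with $g(r)=\chi(r-\lambda)$, where $\chi$ is as in the proof of Lemma~\ref{lem:window}. Since $L$ has $\bO(n^{p-1})$ eigenvalues in $[n,n+1]$, we obtain
\[
 \big|\Tr\big(TF\car_{[0,\lambda]}(|D|)\big)\big|\leq C\lambda^{p-1}+C\sum_{1\leq n\leq\lambda+1}n^{p-2}=\bO(R_p(\lambda)).
\]
Together with~(\ref{eq:Weyl}) this gives~(\ref{eq:Weylpm}).

Finally, suppose that $\tau(1)=0$. Then $N(\lambda)=\bO(\lambda^{p-1/2})$. Set $w(r)=(1+r/\Lambda)^{1/4-p}$ and $\varphi=rw$. We have $\varphi'+(p-1)\varphi/r\geq w/4$ and $E_\varphi\leq Cw/r$, uniformly in $\Lambda$. Apply~(\ref{eq:Euler}) to $\varphi(r)\chi(r/M-1)$ and let $M\rightarrow\infty$. The bound on $E_\varphi$ persists, and the derivative of the cut-off contributes $\bO(w(M)N(2M))$ to the left-hand side, which tends to $0$. As $w/r$ is decreasing, we get
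\[
 \Tr w(L)\leq C\Tr\big(L^{-1}w(L)\big)\leq\tfrac12\Tr w(L)+C',
\]
where $\Tr w(L)<\infty$ and the constants do not depend on $\Lambda$. Letting $\Lambda\rightarrow\infty$ gives $\dim\sH\leq2C'$, a contradiction. Hence $\tau(1)>0$.
\end{proof}

\subsection{The order one condition}
In the commutative case the growth assumption can be dropped. As in Vafa--Witten~\cite{VW}, we conjugate $D$ by rapidly oscillating unitaries.

\begin{proposition}\label{prop:order-one}
Assume that $[da,a]=0$ for every selfadjoint $a\in\sA$. Then $N(\lambda)$ grows at most polynomially, and so Theorem~\ref{thm:Weyl} applies.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:frame}(2) we have $1\equiv\sum X_kV_kY_k \bmod\sI$, where $X_k,Y_k\in\sR$ and $V_k=i\delta(a_k)$ with $a_k=a_k^*\in\sA$. Write $t=f_0(t)+f_+(t)+f_-(t)$, where $|f_0|\leq2\eta$ and $f_\pm$ is smooth and supported in $\{\pm t\geq\eta\}$. Fix $\eta>0$ so small that $\|\sum X_kf_0(V_k)Y_k\|\leq\frac12$. Relabel the pairs $(\mp a_k,f_\pm(V_k)Y_k)$ as $(a_k,Z_k)$, $1\leq k\leq n$. Then $Z_k\in\sR$, and for all $u\in\sH$,
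\begin{equation}\label{eq:elliptic}
 \|u\|\leq C\sum_k\|Z_ku\|+C\|L^{-1}u\|,\qquad\big\langle Z_ku,\,i\delta(a_k)Z_ku\big\rangle\leq-\eta\|Z_ku\|^2 .
\end{equation}

Let $\varepsilon,\varkappa\in(0,\frac12)$, let $\lambda\geq\varkappa^{-1}$, and set $\lambda'=(1-\varkappa)\lambda$. By assumption,
\[
 D_k:=e^{-i\varepsilon\lambda a_k}De^{i\varepsilon\lambda a_k}=D+i\varepsilon\lambda\,da_k .
\]
Suppose that $N(\lambda)>(n+1)N(\lambda')$. By counting dimensions we find a unit vector $u$ in the range of $\car_{(\lambda',\lambda]}(L)$ such that each $v_k:=Z_ku$ is orthogonal to the range of $\car_{[0,\lambda']}(|D_k|)$. In particular,
\[
 \|D_kv_k\|^2\geq\lambda^2\|v_k\|^2-C\varkappa\lambda^2 .
\]
On the other hand, $\|(L-\lambda)v_k\|\leq C\varkappa\lambda$, and $[D^2,a_k]-L\delta(a_k)-\delta(a_k)L$ is bounded. Using~(\ref{eq:elliptic}) we get
\begin{align*}
 \|D_kv_k\|^2&=\|Dv_k\|^2+\varepsilon\lambda\big\langle v_k,i[D^2,a_k]v_k\big\rangle+\varepsilon^2\lambda^2\|da_k\,v_k\|^2\\
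 &\leq\big(1-2\eta\varepsilon+C\varepsilon^2\big)\lambda^2\|v_k\|^2+C\varkappa\lambda^2 .
\end{align*}
The constants do not depend on $\varepsilon$, $\varkappa$ or $\lambda$. Fix $\varepsilon$ with $C\varepsilon\leq\eta$. Then $\eta\varepsilon\|v_k\|^2\leq C\varkappa$. As $\|L^{-1}u\|\leq2\varkappa$, this contradicts~(\ref{eq:elliptic}) once $\varkappa$ is small enough. For such a $\varkappa$ we thus have $N(\lambda)\leq(n+1)N((1-\varkappa)\lambda)$ for all $\lambda\geq\varkappa^{-1}$. Iterating gives a polynomial bound.
\end{proof}

\section{Spectral Characterization of Orientability}\label{sec:converse}
In this section we construct an orientation from the spectrum alone. Let $D$ be selfadjoint with compact resolvent, and graded by $\gamma$ if $p$ is even. We denote by $\Omega^k$ the span of the operators $a_0\,da_1\cdots da_k$ with $a_i\in\sA_D$. It is an $\sA_D$-bimodule, and $\Omega^j\Omega^k\subseteq\Omega^{j+k}$. Set $\mathscr{Z}=\pi(Z_p(\sA_D,\sA_D))$. Applying~(\ref{eq:hoch}) to the cocycle $d\cup\cdots\cup d$ and to chains of degree $p+1$ shows that
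\begin{equation}\label{eq:boundaries}
 [\Omega^p,\sA_D]\subseteq\mathscr{Z}.
\end{equation}

Suppose that $D$ has infinitely many eigenvalues of each sign. Write them as $\pm\lambda_j^\pm$, with $0<\lambda_0^\pm\leq\lambda_1^\pm\leq\cdots$. We have $\sH=\sH_0\oplus\ker D$, where $\sH_0=\ell^2\otimes\C^2$. On $\sH_0$ we have $D=\op{diag}(\Lambda^+,-\Lambda^-)$, with $\Lambda^\pm=\op{diag}(\lambda_j^\pm)$. Set
\[
 \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
If $p$ is even, then $\Lambda^+=\Lambda^-$, and we choose the basis so that $\gamma=1\otimes\sigma_1$ on $\sH_0$. Operators on $\sH_0$ are extended by $0$ on $\ker D$.

\begin{lemma}\label{lem:forms}
Assume that $\lambda_j^+-\lambda_j^-$ is bounded, and that there is an injective map $j\mapsto s(j)$ such that $1\leq\lambda^\pm_{s(j)}-\lambda_j^\pm\leq C$. Then $\Omega^p$ contains every operator on $\sH_0$ that lies in $\sR$ and commutes with $\gamma$.
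\end{lemma}
\begin{proof}
The operators $\Lambda^\pm$ define the same algebra $\sR_0$ of regular operators on $\ell^2$. The regular operators on $\sH_0$ form the algebra $\sR_0\otimes M_2(\C)$, and $\sR_0\otimes1\subseteq\sA_D$. Let $S\in\sR_0$ be the isometry of $\ell^2$ induced by $s$, and set $\Delta_\pm=\op{diag}(\lambda^\pm_{s(j)}-\lambda^\pm_j)$. We have
\[
 \op{diag}(\Delta_+^{-1},\Delta_-^{-1})(S^*\otimes1)\,d(S\otimes1)=1\otimes\sigma_3,\qquad d\big((\Lambda^++\Lambda^-)^{-1}\otimes\sigma_1\big)=1\otimes\sigma_3\sigma_1 .
\]
Both operators therefore lie in $\Omega^1$. We now take products of $p$ of them. If $p$ is even, we obtain $1\otimes 1$ and $1\otimes\sigma_1$, which span the matrices commuting with $\gamma$. If $p$ is odd, we obtain $1\otimes\sigma_3$ and $1\otimes\sigma_3\sigma_1$. In that case $1\otimes\sigma_3\in\sA_D$, and so we get all of $1\otimes M_2(\C)$. It only remains to multiply by $\sR_0\otimes1$.
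\end{proof}

\begin{theorem}\label{thm:converse}
Let $p\geq2$, and suppose that $D$ does not have exponential growth. The following conditions are equivalent.
\begin{enumerate}
 \item[(i)] There is an algebra $\sA$ such that $(\sA,\sH,D)$ is regular and $p$-orientable.
 \item[(ii)] $N^\pm(\lambda)=\kappa\lambda^p+\bO(\lambda^{p-1})$ for some $\kappa>0$.
 \item[(iii)] $\lambda_j^\pm=(j/\kappa)^{1/p}+\bO(1)$ for some $\kappa>0$.
\end{enumerate}
If they hold, then we may take $\sA$ finitely generated and the cycle in $Z_p(\sA,\sA)$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:Weyl} gives (i)$\Rightarrow$(ii), and the equivalence of (ii) and (iii) is elementary. Assume (iii). Lemma~\ref{lem:forms} applies with $s(j)=\lceil(j^{1/p}+M)^p\rceil$ for $M$ large.

Let $D_0$ be the Dirac operator of a flat torus $\mathbb{T}^p$ with a non-trivial spin structure, so that $D_0$ is invertible. By counting lattice points, we can scale the torus so that $D_0$ satisfies (ii) with the same $\kappa$. We identify the space of $L^2$-spinors with $\sH_0$ by matching the ordered eigenvectors, compatibly with the gradings. On $\sH_0$ we then have $D=D_0+B$, where $B$ is bounded and diagonal. Hence $D$ and $D_0$ have the same regular operators on $\sH_0$, and $C^\infty(\mathbb{T}^p)\subseteq\sA_D$.

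Let $c_0$ be the usual orientation cycle of the torus. The derivations $[D,\cdot\,]$ and $[D_0,\cdot\,]$ differ by the inner derivation $[B,\cdot\,]$. By (H1),
\[
 \pi(c_0)-\gamma|_{\sH_0}=\sum[X_i,a_i],
\]
where $a_i\in C^\infty(\mathbb{T}^p)$ and the $X_i$ are regular operators on $\sH_0$. The left-hand side commutes with $\gamma$, so we may replace $X_i$ by $\frac12(X_i+\gamma X_i\gamma)$. Lemma~\ref{lem:forms} and~(\ref{eq:boundaries}) now give $\gamma|_{\sH_0}\in\mathscr{Z}$.

Next, let $\xi\in\ker D$ be a unit eigenvector of $\gamma$. Pick a unit vector $w\in\C^2$ of the same parity, and set $\zeta=\epsilon_0\otimes w$, where $\epsilon_0$ is the first basis vector of $\ell^2$. By (iii) the unilateral shift $U$ lies in $\sR_0$. We have
\[
 \xi\xi^*=\big[\xi\zeta^*,\zeta\xi^*\big]+\big[U^*\otimes ww^*,U\otimes1\big].
\]
The rank-one operators $\xi\zeta^*$ and $\zeta\xi^*$ lie in $\sA_D$. By Lemma~\ref{lem:forms}, $U^*\otimes ww^*$ and $\xi\zeta^*=(\xi\zeta^*)(\zeta\zeta^*)$ lie in $\Omega^p$. Hence $\xi\xi^*\in\mathscr{Z}$. It follows that $\gamma\in\mathscr{Z}$, that is, $\gamma=\pi(c)$ for a cycle $c$ over $\sA_D$. We take for $\sA$ the unital $*$-algebra generated by the entries of $c$.
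\end{proof}

\begin{remark}
We do not claim that this triple satisfies the order one condition or has a real structure.
\end{remark}

\begin{example}\label{ex:exp}
Let $\lambda_j^\pm=\log(j+2)$ and $\ker D=0$. Lemma~\ref{lem:forms} applies with $s(j)=3j+4$. The maps $j\mapsto2j$ and $j\mapsto2j+1$ induce isometries $S_0,S_1\in\sR_0\otimes1$, and $\gamma=[\gamma S_0^*,S_0]+[\gamma S_1^*,S_1]$. By~(\ref{eq:boundaries}) the triple $(\sA_D,\sH,D)$ is $p$-orientable. Thus exponential growth occurs for every $p$.
\end{example}

\section{Connes' Integration on Noncommutative Manifolds}\label{sec:int}
In this section we keep the assumptions of Theorem~\ref{thm:Weyl}. In particular $|D|^{-p}\in\sL_{1,\infty}$, where negative powers of $|D|$ are taken to vanish on $\ker D$. By~(\ref{eq:Weyl}) we have $|\tau(T)|\leq\tau(1)\|T\|$, and so $\tau$ extends to the norm closure of $\sA^c$.

\begin{theorem}\label{thm:meas}
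For every $T\in\sA^c$ the operator $S=|D|^{-p/2}T|D|^{-p/2}$ is hypermeasurable and spectrally measurable, and its noncommutative integral is $\tau(T)$. If $T=T^*$, then $\lim j\lambda_j^\pm(S)=\tau(T_\pm)$.
\end{theorem}
\begin{proof}
Finite-rank perturbations do not affect the statement, so we replace $|D|$ by $L$. The operators $S$ and $TL^{-p}$ have the same non-zero eigenvalues. By~(\ref{eq:KLPS}), (\ref{eq:Weyl}) and summation by parts,
\[
 \sum_{j<n}\lambda_j(S)=\sum_{j<n}\ell_j^{-p}\langle e_j,Te_j\rangle+\bO(1)=p\,\tau(T)\log\ell_n+\bO(1)=\tau(T)\log n+\bO(1).
\]
This is the criterion~(\ref{eq:hyper}).

Let $T=T^*$, and let $m$ be the measure on $\R$ defined by $\int f\,dm=\tau(f(T))$. Given $\varepsilon\in(0,1)$, choose $g\in C_c^\infty((0,\infty))$ equal to $r^{-p/2}$ on $[\varepsilon,\varepsilon^{-2}]$, with $0\leq g\leq\min(r^{-p/2},2\varepsilon^{-p/2})$. Set $S_\lambda=g(L/\lambda)Tg(L/\lambda)$. The operator $g(L/\lambda)$ has rank $\bO(\lambda^p)$, and $\|[g(L/\lambda),T]\|=\bO(\lambda^{-1})$. Applying~(\ref{eq:Weyl}) to $T^k$ we get, for $k\geq1$,
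\[
 \lim_{\lambda\rightarrow\infty}\lambda^{-p}\Tr S_\lambda^k=\iint\big(tg(r)^2\big)^k\,dm(t)\,d(r^p).
\]
Let $n(s;\cdot)$ count the eigenvalues greater than $s$. By the method of moments, for all but countably many $s>0$, the quantity $\lambda^{-p}n(s;S_\lambda)$ tends to the measure of $\{tg(r)^2>s\}$. For large $\lambda$, the difference $\lambda^pS-S_\lambda$ is the sum of an operator of rank at most $C\varepsilon^p\lambda^p$ and an operator of norm at most $C\varepsilon^{p/2}$. Using the min-max principle and letting $\varepsilon\rightarrow0$, we obtain
\[
 \lim_{\lambda\rightarrow\infty}\lambda^{-p}n(\lambda^{-p};S)=\iint_{t>r^p}dm(t)\,d(r^p)=\tau(T_+).
\]
Equivalently, $j\lambda_j^+(S)\rightarrow\tau(T_+)$. We get the negative eigenvalues from $-T$, and general $T$ from its real and imaginary parts.
\end{proof}

\begin{corollary}\label{cor:real}
Suppose that the triple has a real structure $J$. Then the conclusions of Theorem~\ref{thm:Weyl} and Theorem~\ref{thm:meas} hold for all $T\in\sA$. If moreover $[da,Ja'J^{-1}]=0$ for all $a,a'\in\sA$, then they hold on the algebra generated by $\sA$ and $[D,\sA]$.
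\end{corollary}
\begin{proof}
Conjugation by $J$ preserves $\sA_D$ and takes $c$, up to sign, to an orientation of $(J\sA J^{-1},\sH,D)$. The operators in the statement belong to $(J\sA J^{-1})^c$, so both theorems apply to them.
\end{proof}

\section{Connes' Reconstruction Conjecture}\label{sec:rec}
In this section $(\sA,\sH,D)$ is commutative and satisfies conditions (2)--(5) of the introduction, with an arbitrary positive functional $\mu$. By Proposition~\ref{prop:order-one} and Theorem~\ref{thm:Weyl} we have
\begin{equation}\label{eq:dim}
 N(\lambda)=\bO(\lambda^p).
\end{equation}
We set $\sE=\sH^\infty$, and we identify the norm closure of $\sA$ with $C(X)$, where $X$ is compact.

\subsection{Smooth functions}
The following lemma is essentially in~\cite[Section~2]{Co13}. We prove it since our $\mu$ is more general.

\begin{lemma}\label{lem:calculus}
The functional $\mu$ is given by a positive measure on $X$ with full support. Any $f\in C(X)$ that preserves $\sE$ belongs to $\sA$. In particular, $\sA$ contains all smooth functions of finitely many selfadjoint elements of $\sA$.
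\end{lemma}
\begin{proof}
By (5) there are finitely many $\xi_i,\eta_i\in\sE$ such that $\xi=\sum(\xi_i|\xi)\eta_i$ for all $\xi\in\sE$. The matrix $((\xi_i|\eta_j))$ is idempotent, so its trace $\rho$ takes values in the non-negative integers. The indicator function of $\{\rho=0\}$ is a polynomial in $\rho$ and annihilates every $\eta_j$. Hence it is zero, and $\rho$ is invertible in $\sA$.

The formula $\mu(a)=\sum\langle\xi_i,a\rho^{-1}\eta_i\rangle$ shows that $\mu$ is norm continuous. Thus $\langle\xi,f\eta\rangle=\int f(\xi|\eta)\,d\mu$ for all $f\in C(X)$. As $C(X)$ acts faithfully, $\mu$ has full support. If $f$ preserves $\sE$, then $(\xi_i|f\eta_i)$ and $f(\xi_i|\eta_i)$ have the same integral against every $a\in\sA$, and so they agree. Therefore $f=\rho^{-1}\sum(\xi_i|f\eta_i)\in\sA$. The last assertion follows because the functions in question lie in $\sR$.
\end{proof}

It follows that $\sA$ contains partitions of unity subordinate to any open cover of $X$, and is stable under holomorphic functional calculus. We may therefore put the Hermitian module in standard form (see~\cite[VI.1]{Co94}):
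\[
 \sE=e\sA^m,\qquad e=e^*=e^2\in M_m(\sA),\qquad(\xi|\eta)=\sum\overline{\xi^i}\eta^i .
\]
From now on the $\eta_i$ are the columns of $e$, and $\rho=\sum(\eta_i|\eta_i)$. Endomorphisms of $\sE$ are matrices over $\sA$, so they have values at points of $X$. By (2) and (3) each $da$ is an endomorphism.

\subsection{Vector fields}
Let $\sV$ be the set of derivations $v:\sA\rightarrow\sA$ for which there is $w_v\in\sA$ such that
\begin{equation}\label{eq:parts}
 \int v(a)\,d\mu=\int w_v\,a\,d\mu\qquad\forall a\in\sA .
\end{equation}
By the Leibniz rule, $\sV$ is an $\sA$-module and a Lie algebra, and its elements do not increase supports. It is spanned by its \emph{real} elements, those that commute with complex conjugation. The entries $v_{ij}(a)=(\eta_i|da\,\eta_j)$ of the matrix $da$ define elements of $\sV$, since
\[
 \int v_{ij}(a)\,d\mu=\langle\eta_i,[D,a]\eta_j\rangle=\int\big((D\eta_i|\eta_j)-(\eta_i|D\eta_j)\big)a\,d\mu .
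\]
The formula $D\xi=\sum_j(d\xi^j\,\eta_j+\xi^jD\eta_j)$ shows that $D$ is given by a matrix with entries in $\sV+\sA$.

\begin{lemma}\label{lem:rank}
Let $q\in X$. There are an open neighborhood $U$ of $q$, selfadjoint $x^1,\ldots,x^p\in\sA$, real $\partial_1,\ldots,\partial_p\in\sV$, and $f\in\sA$, such that on $U$ we have
\begin{gather}
 \partial_i(x^j)=\delta_{ij},\qquad[\partial_i,\partial_j]=0,\qquad v=\sum_jv(x^j)\partial_j\quad\forall v\in\sV,\label{eq:coord}\\
 \gamma=f\sum_{s\in\mathfrak{S}_p}\op{sgn}(s)\,dx^{s(1)}\cdots dx^{s(p)}.\label{eq:gamma}
\end{gather}
\end{lemma}
\begin{proof}
Define the rank at $q$ to be the dimension of the space of functionals $a\mapsto v(a)(q)$, $v\in\sV$. Suppose that it is at least $k$. Then there are real $\partial_1,\ldots,\partial_k\in\sV$ and selfadjoint $x^1,\ldots,x^k\in\sA$ such that $(\partial_i(x^j))$ is invertible at $q$. By Lemma~\ref{lem:calculus} we may arrange that $\partial_i(x^j)=\delta_{ij}$ on a neighborhood $U$ of $q$.

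If $a\in\sA$ is supported in $U$, then repeated use of~(\ref{eq:parts}) shows that $\int e^{i\theta\cdot x}a\,d\mu$ decays rapidly in $\theta\in\R^k$. Let $\xi\in\sE$ be a unit vector supported in $U$. By Schur's test, if $M$ is large, then all finite sums over $\theta\in M\Z^k$ satisfy
\[
 \Big\|\sum z_\theta e^{i\theta\cdot x}\xi\Big\|^2\geq\frac12\sum|z_\theta|^2,\qquad\Big\|\sum z_\theta e^{i\theta\cdot x}\xi'\Big\|^2\leq C\sum|z_\theta|^2,
\]
where $\xi'$ is $D\xi$ or $dx^j\xi$. We also have $D(e^{i\theta\cdot x}\xi)=e^{i\theta\cdot x}(D\xi+i\sum\theta_j\,dx^j\xi)$. Hence $\|Du\|\leq C\lambda\|u\|$ on the span of the vectors $e^{i\theta\cdot x}\xi$ with $|\theta|\leq\lambda$, for $\lambda\geq1$. This gives $N(C\lambda)\geq C^{-1}\lambda^k$, and so $k\leq p$ by~(\ref{eq:dim}). Thus the rank is at most $p$ everywhere.

For $v_1,\ldots,v_p\in\sV$ consider the bracket $\langle v_1,\ldots,v_p\rangle\in\sA$ defined by $c$, with $\sM=\sA$. By~(\ref{eq:homotopy}) and (H2) it is alternating. Each entry of the matrix $\gamma=\pi(c)$ is a sum of such brackets of the $v_{ij}$. Since $\gamma(q)^2=e(q)\neq0$, some bracket is non-zero at $q$. Thus the rank is exactly $p$ everywhere.

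Choose $U$, $x^j$ and $\partial_j$ as above, with $k=p$. At each point of $U$ the $\partial_j$ give a basis of the space of functionals, dual to the $x^j$. This proves the expansion of $v$ in~(\ref{eq:coord}), and applying it to $v=[\partial_i,\partial_j]$ gives $0$. It also shows that $da=\sum\partial_j(a)\,dx^j$ on $U$. As the bracket is alternating, we get~(\ref{eq:gamma}) with $f=\langle\partial_1,\ldots,\partial_p\rangle$.
\end{proof}

\subsection{Elliptic estimates}
By Lemma~\ref{lem:rank} and a partition of unity, the module $\sV$ is generated by finitely many real elements $v_1,\ldots,v_n$. On $\sA$, and componentwise on $\sE$, we define
\[
 \|a\|_k^2=\sum_{l\leq k}\ \sum_{i_1,\ldots,i_l}\int|v_{i_1}\cdots v_{i_l}a|^2\,d\mu .
\]
Let $\op{Diff}^k$ be the space of operators on $\sE$ given by matrices whose entries are $\sA$-linear combinations of products of at most $k$ elements of $\sV$. Then $D\in\op{Diff}^1$. For $v\in\sV$ set $\nabla_v\xi=e\,v(\xi)$, so that $v(\xi)=\nabla_v\xi+v(e)\xi$. Since $\sV$ is a Lie algebra, we have $[\nabla_v,\op{Diff}^k]\subseteq\op{Diff}^k$. By~(\ref{eq:parts}), every $P\in\op{Diff}^{2k}$ satisfies $|\langle\xi,P\xi\rangle|\leq C\|\xi\|_k^2$.

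\begin{lemma}\label{lem:elliptic}
For every $k\geq0$, the norms $\|\xi\|_k$ and $\|L^k\xi\|$ are equivalent on $\sE$.
\end{lemma}
\begin{proof}
We use the notation of Lemma~\ref{lem:rank}. Set $\sigma^j=i\,dx^j$ and $G^{jl}=\frac12(\sigma^j\sigma^l+\sigma^l\sigma^j)$. These are selfadjoint endomorphisms. For $\theta,\zeta\in\R^p$ put $\sigma(\theta)=\sum\theta_j\sigma^j$ and $G(\theta,\zeta)=\sum G^{jl}\theta_j\zeta_l$.

We first show that the $G^{jl}$ commute. By regularity, $[D^2,[D^2,\zeta\cdot x]]L^{-2}$ is bounded. Since $e^{-it\theta\cdot x}De^{it\theta\cdot x}=D+t\sigma(\theta)$, it follows that
\[
 \big[(D+t\sigma(\theta))^2,[(D+t\sigma(\theta))^2,\zeta\cdot x]\big]\xi=\bO(t^2)\qquad\forall\xi\in\sE .
\]
The coefficient of $t^3$ must vanish, and so $[G(\theta,\theta),G(\theta,\zeta)]=0$. Replacing $\theta$ by $\theta+s\zeta$ and taking the coefficient of $s$ gives $[G(\theta,\theta),G(\zeta,\zeta)]=0$, as required.

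At a point of $U$, the $G^{jl}$ therefore act on each joint eigenspace as the entries of a real positive semi-definite matrix $(g^{jl})$. We claim that it is positive definite. Otherwise, after a linear change of the $x^j$, the space $K=\ker G^{11}=\ker\sigma^1$ is non-zero. Semi-definiteness gives $G^{1l}=0$ on $K$, and so each $\sigma^l$ preserves $K$. By~(\ref{eq:gamma}) $\gamma$ then vanishes on $K$, which contradicts $\gamma^2=1$.

Write $\nabla_j=\nabla_{\partial_j}$. On $U$ the operator $D+i\sum\sigma^j\nabla_j$ is an endomorphism. For $\xi$ supported in a fixed compact subset of $U$ we have
\[
 \Big\|\sum_j\sigma^j\nabla_j\xi\Big\|^2=\sum_{j,l}\big\langle\nabla_j\xi,G^{jl}\nabla_l\xi\big\rangle+\frac12\sum_{j,l}\big\langle\nabla_j\xi,[\sigma^j,\sigma^l]\nabla_l\xi\big\rangle .
\]
By the claim and compactness, the first sum is at least $C^{-1}\sum\|\nabla_j\xi\|^2$. In the second sum we integrate by parts. By antisymmetry in $j,l$, second derivatives occur only through $[\nabla_j,\nabla_l]\in\op{Diff}^1$. Hence this sum is $\bO(\|\xi\|_0\|\xi\|_1)$. A partition of unity now gives
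\[
 \|\xi\|_1\leq C\big(\|D\xi\|_0+\|\xi\|_0\big)\qquad\forall\xi\in\sE .
\]
Apply this to $P\xi$, where $P$ is a product of $k$ of the $\nabla_{v_i}$. As $[D,P]\in\op{Diff}^k$, we get $\|\xi\|_{k+1}\leq C(\|D\xi\|_k+\|\xi\|_k)$. By induction, $\|\xi\|_k\leq C\|L^k\xi\|$. The reverse inequality holds because $D^k\in\op{Diff}^k$.
\end{proof}

The map $a\mapsto(a\eta_i)_i$ from $\sA$ to $\sE^m$ has the left inverse $(\xi_i)_i\mapsto\rho^{-1}\sum(\eta_i|\xi_i)$, and both maps are bounded for each norm $\|\cdot\|_k$. Since $L^{-1}$ is compact, Lemma~\ref{lem:elliptic} shows that $\sE$ and $\sA$ are Fr\'echet spaces in which bounded sets are relatively compact. By the closed graph theorem the inclusion $\sA\subseteq C(X)$ is continuous. Hence multiplication in $\sA$ is continuous.

\subsection{Flows}
The elliptic estimates allow us to exponentiate vector fields.

\begin{lemma}\label{lem:flow}
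Let $v\in\sV$ be real. For each $a\in\sA$, the equation $a'(t)=v(a(t))$ has a unique smooth $\sA$-valued solution $\Phi_ta$ with $\Phi_0a=a$. We have $\|\Phi_ta\|_k\leq e^{C_k|t|}\|a\|_k$, and $\Phi_ta=a\circ\phi_t$ for a continuous flow $\phi_t$ on $X$.
\end{lemma}
\begin{proof}
We first solve $\xi'=\nabla_v\xi$ in $\sE$. Set $P_\lambda=\car_{[0,\lambda]}(|D|)$. Let $\xi_\lambda(t)$ solve $\xi_\lambda'=P_\lambda\nabla_v\xi_\lambda$ in the range of $P_\lambda$, with initial value $P_\lambda\xi(0)$. By~(\ref{eq:parts}) the formal adjoint of $\nabla_v$ is $w_v-\nabla_v$. With $Q=(1+D^2)^k$ we get
\[
 \frac{d}{dt}\langle\xi_\lambda,Q\xi_\lambda\rangle=\big\langle\xi_\lambda,\big([Q,\nabla_v]+w_vQ\big)\xi_\lambda\big\rangle .
\]
The operator on the right lies in $\op{Diff}^{2k}$. By Lemma~\ref{lem:elliptic} and Gronwall's lemma, $\xi_\lambda$ and $\xi'_\lambda$ are bounded in $\sE$, locally uniformly in $t$. By the Arzel\`a--Ascoli theorem a subsequence converges to a solution, which is smooth in $t$.

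If $\xi(t)$ and $\eta(t)$ are two such solutions, then $(\eta(t)|\xi(t))$ solves $a'=v(a)$. As $a=\sum(\eta_i|\rho^{-1}a\eta_i)$, this proves existence. By~(\ref{eq:parts}) every solution satisfies $|\frac{d}{dt}\|a\|_k^2|\leq C\|a\|_k^2$. This gives the stated bound, and uniqueness on any interval containing $0$.

Products and conjugates of solutions are solutions, so the $\Phi_t$ form a group of $*$-automorphisms of $\sA$. They preserve spectra. By Lemma~\ref{lem:calculus} they are therefore isometric for the supremum norm. Thus they extend to a strongly continuous group of automorphisms of $C(X)$, that is, to a continuous flow on $X$.
\end{proof}

\subsection{Charts}
We can now show that the functions $x^j$ of Lemma~\ref{lem:rank} are local coordinates.

\begin{theorem}\label{thm:rec}
The space $X$ is a closed orientable smooth manifold of dimension $p$, and $\sA=C^\infty(X)$. Moreover, $\sH^\infty$ is the space of smooth sections of a vector bundle over $X$, on which $D$ acts as an elliptic differential operator of order one.
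\end{theorem}
\begin{proof}
Let $q\in X$, and take $U$, $x^j$, $\partial_j$ from Lemma~\ref{lem:rank}, with $x(q)=0$. Let $\Phi^j$ be the group generated by $\partial_j$. For $t\in\R^p$ set $\Phi_t=\Phi^1_{t_1}\cdots\Phi^p_{t_p}$, and write $\Phi_ta=a\circ\phi_t$. Inside $U$ the flow of $\partial_j$ increases $x^j$ at unit speed and fixes the other $x^i$.

Choose an open neighborhood $U_0$ of $q$, a number $\varepsilon>0$ and a compact set $K\subseteq U$ with the following property. Any path that starts in $U_0$ and follows at most $p$ of the flows, each for a time in $[-\varepsilon,\varepsilon]$, stays in $K$.

Let $a\in\sA$ be supported in $U_0$, and let $t\in(-\varepsilon,\varepsilon)^p$. All the partial products $\Phi^i_{t_i}\cdots\Phi^p_{t_p}a$ are supported in $K$, and the $\partial_j$ commute on $U$. By uniqueness in Lemma~\ref{lem:flow}, we may move $\partial_j$ through each factor $\Phi^i_{t_i}$ in $\Phi_ta$. Hence
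\begin{equation}\label{eq:commute}
 \frac{\partial}{\partial t_j}\Phi_ta=\partial_j\Phi_ta .
\end{equation}

For $W\in C_c^\infty(\R^p,\sA)$, let $W[x]$ be the function $y\mapsto W(x(y))(y)$ on $X$. By Fourier inversion it is an integral of the elements $\hat W(\theta)e^{i\theta\cdot x}$, and this integral converges in $\sA$. Thus $W[x]\in\sA$, and on $U$ we have $\partial_j(W[x])=(\partial_jW+\partial W/\partial t_j)[x]$. For $\chi\in C_c^\infty((-\varepsilon,\varepsilon)^p)$ we set
\[
 a_\chi:=W[x],\qquad\text{where}\quad W(t)=\chi(t)\Phi_{-t}a .
\]
Then $a_\chi$ is supported in $K$, and~(\ref{eq:commute}) gives $\partial_j(a_\chi)=a_{\partial\chi/\partial t_j}$.

Set $Z=x^{-1}(0)\cap U_0$. If $a_\chi(y)\neq0$, then $\phi_{-x(y)}(y)\in U_0$. The path from this point back to $y$ stays in $U$, and so this point lies in $Z$. Thus $\sup|a_\chi|\leq\sup|\chi|\,\sup_Z|a|$. Combining these facts with~(\ref{eq:coord}) we get
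\[
 \|a_\chi\|_k\leq C_{k,\chi}\sup_Z|a|\qquad\forall k\geq0 .
\]
Fix $\chi$ with $\chi(0)=1$, so that $a_\chi=a$ on $Z$. Consider the space of restrictions $a|_Z$, where $a\in\sA$ is supported in $U_0$, with the supremum norm. Since bounded sets of $\sA$ are relatively compact in $C(X)$, its unit ball is totally bounded. So this space is finite-dimensional. As $\sA$ contains bump functions, $Z$ is finite.

If $y$ is close to $q$, then $\phi_{-x(y)}(y)$ is a point of $Z$ close to $q$, and hence is equal to $q$. Thus $y=\psi(x(y))$, where $\psi(t):=\phi_{-t}^{-1}(q)$. We also have $x(\psi(t))=t$ for small $t$. Therefore $x$ is a homeomorphism from a neighborhood of $q$ onto a neighborhood of $0$ in $\R^p$.

For every $a\in\sA$ the function $a\circ\psi(t)=(\Phi_{-t}^{-1}a)(q)$ is smooth. In particular, these charts are smoothly compatible, and $\sA\subseteq C^\infty(X)$. Lemma~\ref{lem:calculus} and a partition of unity give the reverse inclusion. The assertions on $\sH^\infty$ and $D$ follow from $\sE=e\sA^m$ and from the positivity of $\sigma(\theta)^2$ established in Lemma~\ref{lem:elliptic}.

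Finally, the differential $p$-form associated with $c$ is locally a constant multiple of $f$ times the coordinate volume form, with $f$ as in~(\ref{eq:gamma}). So it vanishes nowhere. The sum in~(\ref{eq:gamma}) is selfadjoint or skew-adjoint, depending only on $p$. Since $\gamma=\gamma^*$, the form is real up to a constant factor, and it orients $X$.
\end{proof}

\end{document}
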